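\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Diameter and Covering Time for Percolation on the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q^d_p$ be the random subgraph of the $d$-dimensional hypercube that keeps each edge with probability $p=c/d$. We prove that for every $c>1$ the diameter of its giant component is $(D(c)+o(1))d$ with high probability, for an explicit constant $D(c)$. The same method shows that the covering time of Richardson's model on the hypercube, first studied by Fill and Pemantle in 1993, converges to an explicit constant close to $1.435$. In both models the extreme distances end at the tops of narrow towers, as in sparse random graphs and digraphs. On the cube, the heights of the towers compete with the Hamming distance between their bases, and the constants express the best compromise.
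\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $Q=Q^d$ for the graph on $\{0,1\}^d$ in which two vertices are adjacent if they differ in one coordinate. Fix $c>1$, declare each edge \emph{open} independently with probability $p=c/d$, and let $Q^d_p$ be the graph of open edges. We write $\dist$ for the graph distance in $Q^d_p$, and $L_1$ for its largest component. The \emph{diameter} of a graph is the largest finite distance between two of its vertices.

We also consider first-passage percolation on $Q$. Give the edges independent exponential weights $X_e$ of mean $1$, and let $T(u,v)$ be the least total weight of a path from $u$ to $v$. The growing sets $\{v:T(0,v)\le t\}$ form \emph{Richardson's model}, and $\max_v T(0,v)$ is its \emph{covering time}.

Bollob\'as, Kohayakawa and \L uczak~\cite{BKL} raised the problem of estimating $\diam(L_1)$ in 1994. Anastos, Diskin, Lichev and Zhukovskii~\cite{ADLZ} recently showed that it has order $d$. For the covering time, the best asymptotic bounds we know of are $1.414\ldots$ from below, due to Fill and Pemantle~\cite{FP}, and $1.574\ldots$ from above, due to Martinsson~\cite{M1}. In this paper we find the leading constant in both problems.

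Let $c_*\in(0,1)$ solve $c_*e^{-c_*}=ce^{-c}$, and put $\kappa=\log(1/c_*)$. For $\beta\in[0,1]$ and $t,x>0$ define
\begin{gather*}
H(\beta)=-\beta\log\beta-(1-\beta)\log(1-\beta),\\
\psi_\beta(t)=\beta\log\sinh t+(1-\beta)\log\cosh t,\qquad
I(x,\beta)=\sup_{t>0}\Big\{x\log\frac{et}{x}-\psi_\beta(t)\Big\}.
\end{gather*}
For $\beta\in(0,1]$, let $\theta(\beta)$ be the unique zero of $\psi_\beta$, and let
\[
\tau_c(\beta)=\min\{x>0: I(x,\beta)\le x\log c\}.
\]

\begin{theorem}\label{thm:diam}
For every $c>1$, both $\diam(L_1)/d$ and $\diam(Q^d_p)/d$ converge in probability to
\[
D(c)=\max_{1/2\le\beta\le1}\Big\{\tau_c(\beta)+\frac{\log2+H(\beta)}{\kappa}\Big\}.
\]
\end{theorem}

\begin{theorem}\label{thm:cover}
Let $\Gamma=\max_{1/2\le\beta\le1}\{\theta(\beta)+H(\beta)\}$. Then, in probability,
\[
\max_{v}T(0,v)\to\Gamma\qquad\text{and}\qquad\max_{u,v}T(u,v)\to\Gamma+\log2 .
\]
\end{theorem}

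\noindent{\bf Remarks.}
\begin{itemize}
\item Numerically $\Gamma\approx1.435$, with the maximum near $\beta=0.59$. The lower bound of Fill and Pemantle is the value at $\beta=1/2$.

\item We have $\tau_c(\beta)=\beta$ when $c\beta\ge e$. For $c\ge2e$ the maximization can therefore be done by hand, and gives
\[
D(c)=\frac{\log(2+2/c_*)}{\log(1/c_*)}.
\]

\item The proof also determines distances between prescribed vertices. If $u$ and $v$ are at Hamming distance $(\beta+o(1))d$ with $\beta>0$, then with probability tending to one $\dist(u,v)$ is either infinite or $(\tau_c(\beta)+o(1))d$. The lower bound is Lemma~\ref{lem:first}, and the upper bound follows from Proposition~\ref{prop:link} and Lemma~\ref{lem:height}. In particular, the typical distance in $L_1$ is asymptotic to $\tau_c(1/2)d$.
\end{itemize}

\textbf{Outline.} Section~\ref{sec:related} reviews earlier work and explains the formulas, and Section~\ref{sec:prelim} collects notation and basic estimates. In Section~\ref{sec:upperproof} we deduce the upper bound of Theorem~\ref{thm:diam} from two estimates. The tools for proving them are developed in Section~\ref{sec:bfs} (exploration), Section~\ref{sec:towers} (towers) and Section~\ref{sec:paths} (paths with given ends), and are put together in Section~\ref{sec:upper}. Section~\ref{sec:lower} gives the lower bound of Theorem~\ref{thm:diam}, and Section~\ref{sec:cover} proves Theorem~\ref{thm:cover}.

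\section{Motivation and Related Work}\label{sec:related}

\subsection{Distances in the random cube}

Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved that $L_1$ contains a positive proportion of the vertices when $c>1$. Its metric structure took much longer to understand. The first polynomial bound on its diameter was the bound $O(d^3)$ of Erde, Kang and Krivelevich~\cite{EKK}. Diskin, Erde, Kang and Krivelevich~\cite{DEKK} improved this to $O(d\log^2d)$, and the correct order $\Theta(d)$ was obtained in~\cite{ADLZ}. Our proof uses none of these diameter bounds.

Fill and Pemantle~\cite{FP} showed that the covering time asymptotically lies between $\frac12\log(2+\sqrt5)+\log2$ and $14.05$. They also located the threshold $p=e/d$ for monotone paths between opposite corners, which agrees with the second remark above. Bollob\'as and Kohayakawa~\cite{BK} lowered the upper bound on the covering time to $1+\log2$. Martinsson~\cite{M1} proved that the passage time between opposite corners tends to $\theta(1)=\log(1+\sqrt2)$, which improved that bound to $\theta(1)+\log2$. He later developed a general theory of point-to-point passage times in Cartesian powers~\cite{M2}. We claim no novelty for the point-to-point constant $\theta$.

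\subsection{Towers in other random graph models}

Our starting point is the work of Addario-Berry, Balle and Perarnau~\cite{ABP} on random $r$-out digraphs. They split a long geodesic into two parts. The first is a narrow tower, in which the neighbourhoods of a vertex stay small for unusually long. Its height is controlled by comparison with a Poisson Galton--Watson tree. The second part begins where the neighbourhood reaches polylogarithmic size. From there on distances are typical, with a failure probability small enough for a union bound over all pairs of vertices.

Thin neighbourhoods play the same role in earlier work on undirected graphs~\cite{BJR,FR,RW}, and in Janson's theorem on the weighted complete graph~\cite{J}. For instance, the diameter of $G(N,c/N)$ is asymptotic to
\begin{equation}\label{eq:meanfield}
\frac{\log N}{\log c}+\frac{2\log N}{\kappa},
\end{equation}
which is a typical distance plus the heights of the two tallest towers.

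On the cube it matters where the towers stand. A given vertex is the base of a tower of height $k$ with probability about $e^{-\kappa k}$. There are about $2^de^{dH(\beta)}$ pairs of vertices at Hamming distance $\beta d$, so the best such pair carries towers of total height $(\log2+H(\beta))d/\kappa$. The distance between the two bases is about $\tau_c(\beta)d$, and optimizing over $\beta$ gives $D(c)$. Taking $t=x$ in the definition of $I$ shows that $I(x,1/2)>\log2$. Hence $D(c)d$ is strictly larger than~\eqref{eq:meanfield} with $N=2^d$, for every $c>1$.

The second step of the scheme of~\cite{ABP} needs a different proof here, because two large subsets of the cube need not be close to each other. We first show that two given vertices are joined by a path of nearly optimal length with probability $e^{-o(d)}$. We then steer two explorations into exponentially many common, disjoint subcubes, and make an independent attempt in each. Several ingredients have precedents. Walks were counted with $\sinh$ and $\cosh$ in~\cite{FP}, and independent trials in disjoint subcubes are a standard device in this area. Martinsson~\cite{M2} analysed optimal paths through a conditioned random walk, and Lemma~\ref{lem:entropy} is a version of his criterion for the first moment bound to be sharp; we derive it from Han's inequality~\cite{Han}. A second moment method for exponential weights appears in~\cite{KS}.

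\section{Notation and preliminaries}\label{sec:prelim}

Asymptotic notation refers to $d\to\infty$, and \emph{whp} means with probability $1-o(1)$. Implied constants may depend on $c$ and on other parameters declared to be fixed. We use Chernoff's bounds and Harris's inequality in their standard forms. Throughout, $s=\lceil d^{3/2}\rceil$. This choice ensures that $s/d\to\infty$ while $ps\log s=o(d)$.

\subsection{The cube}

We add vertices coordinatewise modulo $2$, write $e_1,\dots,e_d$ for the basis vectors, and write $|z|$ for the Hamming weight. For $\beta\ge1/2$, at most $e^{dH(\beta)}$ vertices have weight at least $\beta d$. If $\deg_A(v)$ denotes the number of neighbours of $v$ in $A\subset Q$, then the edge-isoperimetric inequality (see~\cite{Hart}) states that
\begin{equation}\label{eq:iso}
\sum_{v\in A}\deg_A(v)\le|A|\log_2|A|.
\end{equation}

\subsection{Walks}

Let $N_k(z)$ be the number of walks of length $k$ from $0$ to $z$. Such a walk flips coordinate $i$ an odd number of times exactly when $z_i=1$, so
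\begin{equation}\label{eq:gf}
\sum_{k\ge0}N_k(z)\frac{t^k}{k!}=\exp\big(d\,\psi_{|z|/d}(t)\big).
\end{equation}
Keeping one term of the sum and using $k!\le3\sqrt k(k/e)^k$ gives, for $k\ge1$,
\begin{equation}\label{eq:walks}
N_k(z)\le3\sqrt k\,d^k\exp\big(-dI(k/d,|z|/d)\big).
\end{equation}
If $z\ne0$, the right side of~\eqref{eq:gf} is at most $\tanh t\cosh^dt\le te^{dt^2/2}$. With $t=\sqrt{k/d}$ this yields
\begin{equation}\label{eq:short}
N_k(z)\le(k/d)^{1/2}(ekd)^{k/2}.
\end{equation}

\begin{lemma}\label{lem:rate}
Let $\beta\in(0,1]$. For $x>\beta$, the supremum defining $I(x,\beta)$ is attained at the unique $t$ with $t\psi_\beta'(t)=x$. The number $\tau_c(\beta)$ is well defined and at least $\beta$, and $I(x,\beta)<x\log c$ for all $x>\tau_c(\beta)$. Finally, $\tau_c(\beta)$ and $\theta(\beta)$ are non-decreasing in $\beta$ and continuous in $(c,\beta)\in(1,\infty)\times(0,1]$.
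\end{lemma}

\begin{proof}
The function $t\psi_\beta'(t)=\beta t\coth t+(1-\beta)t\tanh t$ increases strictly from $\beta$ to $\infty$. This proves the first claim, and shows that $I$ is continuous on $\{x>\beta\}$. Letting $t\to0$ gives $I(\beta,\beta)=\beta\log(e/\beta)$, and $I(x,\beta)=\infty$ for $x<\beta$. As a supremum of continuous functions, $I$ is lower semicontinuous. It is non-decreasing in $\beta$ because $\psi_\beta$ decreases with $\beta$.

Both $t^{-1}\log\cosh t$ and $t^{-1}\log\sinh t$ are strictly increasing, the latter because $\log\sinh t<t\coth t$. Since
\[
\frac{I(x,\beta)}x=\sup_{r>0}\Big\{\log(er)-r\,\frac{\psi_\beta(rx)}{rx}\Big\},
\]
the ratio $I(x,\beta)/x$ is strictly decreasing on $[\beta,\infty)$. It tends to $0$, because $t/x\to1$ and $\psi_\beta(t)/t\to1$ at the maximizer as $x\to\infty$. Thus $\tau_c(\beta)$ is well defined, and $I(x,\beta)-x\log c$ is positive for $x<\tau_c(\beta)$ and negative for $x>\tau_c(\beta)$. For fixed $x$, either strict inequality survives a small change of $(c,\beta)$, so $\tau$ is continuous. The claims about $\theta$ hold because $\psi_\beta(t)$ is continuous, strictly increasing in $t$ and decreasing in $\beta$.
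\end{proof}

\begin{lemma}\label{lem:first}
Fix $\beta\in(0,1]$ and $0<x<\tau_c(\beta)$. There is $\zeta>0$ such that $\sum_{k\le xd}N_k(z)p^k\le e^{-\zeta d}$ whenever $d$ is large and $\big||z|/d-\beta\big|\le\zeta$.
\end{lemma}

\begin{proof}
By lower semicontinuity there is $\zeta'>0$ with $I(x,\beta')/x\ge\log c+\zeta'$ for all $\beta'$ near $\beta$. Since $I(y,\beta')/y$ is non-increasing in $y$, \eqref{eq:walks} gives $N_k(z)p^k\le3\sqrt k\,e^{-\zeta'k}$ for $k\le xd$. Only the terms with $k\ge|z|\ge\beta d/2$ are non-zero.
\end{proof}

\subsection{Branching processes}

Let $\cT$ be a Galton--Watson tree with Poisson$(c)$ offspring, viewed as a plane tree, and let $Z_k$ be the size of its $k$th generation. Its extinction probability $q$ satisfies $q=e^{-c(1-q)}$ and $cq=c_*$. We use the following estimate of Riordan and Wormald.

\begin{lemma}[\cite{RW}, Lemma 2.1]\label{lem:RW}
There is $C=C(c)$ such that, for all $k\ge1$ and $m\ge2$,
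\[
\Pr(0<Z_k<m)\le C\,c_*^{\,k-\lfloor\log_cm\rfloor}.
\]
\end{lemma}

\section{Theorem~\ref{thm:diam}: upper bound}\label{sec:upperproof}

The \emph{search from $u$} is the following breadth-first search in $Q^d_p$. Initially only $u$ is discovered, and vertices are explored in order of discovery. To explore $w$, we go through $i=1,\dots,d$ and examine the edge from $w$ to $w+e_i$ if $w+e_i$ is undiscovered. If that edge is open, $w+e_i$ becomes discovered. We stop as soon as $s$ vertices are discovered, or when nothing is left to explore.

Let $R(u)$ be the set of discovered vertices, and call $u$ \emph{large} if $|R(u)|=s$. If $u$ is not large then $R(u)$ is its whole component. Set
\[
k(u)=\max_{a\in R(u)}\dist(u,a),\qquad\Delta(u,v)=\max\{|a+b|:a\in R(u),\ b\in R(v)\}.
\]
We think of $k(u)$ as the height of the tower below $u$. The first of our two estimates says that towers which are far apart cannot both be very tall.

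\begin{lemma}\label{lem:pairs}
Fix $\beta\in[1/2,1]$ and $\eps>0$. Whp the following hold.
\begin{enumerate}
\item[(i)] $\kappa k(u)\le(\log2+\eps)d$ for all $u$.
\item[(ii)] $\kappa(k(u)+k(v))\le(\log2+H(\beta)+\eps)d$ for all $u,v$ with $R(u)\cap R(v)=\emptyset$ and $\Delta(u,v)\ge\beta d$.
\end{enumerate}
\end{lemma}

The second says that towers are the only source of delay.

\begin{proposition}\label{prop:link}
Fix $\beta\in(0,1]$ and $\eps>0$. Whp all large $u,v$ with $\Delta(u,v)\le\beta d$ satisfy
\[
\dist(u,v)\le k(u)+k(v)+(\tau_c(\beta)+\eps)d.
\]
\end{proposition}

Both are proved in Section~\ref{sec:upper}. The case $\beta=1$ of the proposition shows that whp every large vertex lies in $L_1$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:diam}]
Fix $\eps>0$, and choose $1/2=\beta_0<\dots<\beta_m=1$ with $H(\beta_{i-1})\le H(\beta_i)+\eps$ for each $i\ge1$. Whp both estimates hold for every $\beta_i$. Assume this, and let $u,v$ lie in the same component.

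If $R(u)$ meets $R(v)$, then by (i),
\[
\dist(u,v)\le k(u)+k(v)\le2(\log2+\eps)d/\kappa\le(D(c)+2\eps/\kappa)d.
\]
Otherwise $u$ and $v$ are large. Let $i$ be minimal with $\Delta(u,v)\le\beta_id$. Using (i) if $i=0$, and (ii) with $\beta_{i-1}$ if $i\ge1$, we get
\[
\kappa(k(u)+k(v))\le(\log2+H(\beta_i)+2\eps)d.
\]
Proposition~\ref{prop:link} with $\beta_i$ now gives $\dist(u,v)\le(D(c)+\eps+2\eps/\kappa)d$. This bounds $\diam(Q^d_p)$, and hence also $\diam(L_1)$.
\end{proof}

\section{Breadth-first search and steering}\label{sec:bfs}

Fix $\alpha\in(1,c)$ and $\delta_0>0$ with $(1-\delta_0)c>\alpha$. When a procedure examines distinct edges one at a time, we regard the answers as an initial segment of an infinite sequence of independent trials with success probability $p$.

\subsection{Growth}

Let $S(u)\subset R(u)$ consist of the vertices whose exploration has not begun when the search from $u$ stops. Every examined edge has an endpoint in $R(u)\setminus S(u)$.

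\begin{lemma}\label{lem:queue}
The probability that $u$ is large and $|S(u)|<(1-1/\alpha)s$ is $e^{-\Omega(s)}$.
\end{lemma}

\begin{proof}
On this event at least $s/\alpha-1$ vertices were fully explored. By~\eqref{eq:iso}, at least $n_0=\lfloor d(s/\alpha-1)-s\log_2s\rfloor$ edges were examined, and fewer than $s$ of them were open. The first $n_0$ trials have $(c/\alpha-o(1))s$ successes on average, so Chernoff's bound applies.
\end{proof}

Given $J\subset\{1,\dots,d\}$ and $S\subset R\subset Q$, let $S'$ be the set of vertices outside $R$ that are joined to $S$ by an open edge whose direction is not in $J$. A \emph{growth step} replaces $(R,S)$ by $(R\cup S',S')$.

\begin{lemma}\label{lem:growth}
Fix $A\ge\alpha/(\alpha-1)$. If $|J|\le\delta_0d$ and $|R|\le\min(A|S|,d^{10})$, then with probability $1-2e^{-\Omega(|S|)}$ we have
\[
\alpha|S|\le|S'|\le2c|S|\qquad\text{and}\qquad|R\cup S'|\le A|S'|.
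\]
\end{lemma}

\begin{proof}
Examine the relevant edges one at a time, skipping those that lead to a vertex already found. Then $|S'|$ is the number of successes. There are at most $d|S|$ trials, so $|S'|\le2c|S|$ except with probability $e^{-\Omega(|S|)}$. In that case~\eqref{eq:iso}, applied to $R\cup S'$, shows that there are at least $((1-\delta_0)d-O(\log d))|S|$ trials. Chernoff's bound for that many initial trials gives the lower bound on $|S'|$. The last inequality follows since $1+A/\alpha\le A$.
\end{proof}

\subsection{Steering into a subcube}

For $J\subset\{1,\dots,d\}$, call the restriction $w_J\in\{0,1\}^J$ the \emph{pattern} of the vertex $w$, and let $Q_\sigma=\{w:w_J=\sigma\}$. A pattern lies \emph{between} $\pi$ and $\sigma$ if it agrees with them wherever they agree with each other.

\begin{lemma}\label{lem:steer}
Fix $\eps>0$ and $A\ge1$. The following holds for every sufficiently small fixed $\delta>0$. Let $|J|\le\delta d$, let $\sigma\in\{0,1\}^J$, and let $S\subset R$ satisfy $|R|=s$ and $|S|\ge s/A$. There is a procedure that, with probability $1-e^{-\Omega(s)}$, finds an open path of length at most $\eps d$ from $S$ to $Q_\sigma$. Every edge that it examines
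\begin{enumerate}
\item[(a)] has no endpoint in $R\setminus S$, and
\item[(b)] has an endpoint whose pattern differs from $\sigma$ and lies between $a_J$ and $\sigma$ for some $a\in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S$ misses $Q_\sigma$, that $A\ge\alpha/(\alpha-1)$ and that $\delta\le\delta_0$. Let $\Lambda_j=\{w:|w_J+\sigma|=j\}$, and note that growth steps do not change patterns. The procedure gives up if any of the likely events below fails.

First perform growth steps until the current pair $(R_0,S_0)$ has $|S_0|\ge d^3$. Then $|R_0|\le A|S_0|\le d^4$. The levels $j$ with $|S_0\cap\Lambda_j|<|R_0\cap\Lambda_j|/(3A)$ contain at most a third of $S_0$, and so do those with $|S_0\cap\Lambda_j|<d^2/6$. Choose a level $j_0\ge1$ of neither kind. Starting from $(R_0\cap\Lambda_{j_0},S_0\cap\Lambda_{j_0})$, perform growth steps until the second set has at least $d^4$ elements. So far we have used $O(\log d)$ steps.

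Now perform rounds $j=j_0,\dots,1$. Round $j$ starts with sets $\hat S\subset\hat R\subset\Lambda_j$ such that
\[
\hat R\supset R_0\cap\Lambda_j,\qquad|\hat S|\ge d^4,\qquad|\hat R|\le3A|\hat S|.
\]
Perform growth steps until $|\hat S|\ge4e^cd^5/j$, which takes at most $1+\log_\alpha(4e^cd/j)$ steps. Then examine all edges from $\hat S$ to $\Lambda_{j-1}\setminus R_0$.

A vertex $y\in\Lambda_{j-1}$ has an open edge to $\hat S$ with probability at least $e^{-c}p\deg_{\hat S}(y)$, independently for different $y$. These lower bounds sum to $e^{-c}pj|\hat S|\ge4d^4$, and the vertices of $R_0$ contribute at most $d^4$. So with probability $1-e^{-\Omega(d^4)}$ we reach at least $d^4$ vertices of $\Lambda_{j-1}\setminus R_0$. Take $d^4$ of them as the new $\hat S$, and let the new $\hat R$ be $\hat S\cup(R_0\cap\Lambda_{j-1})$.

No edge is examined twice, and all sets have size $O(d^5)$. By Lemma~\ref{lem:growth}, each of the $O(d)$ steps therefore fails with probability $e^{-\Omega(s)}$. Properties (a) and (b) hold by construction. The last round reaches $\Lambda_0=Q_\sigma$, along a path of length at most
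\[
O(\log d)+\sum_{j\le\delta d}\Big(2+\log_\alpha\frac{4e^cd}j\Big)\le O(\log d)+\delta d\Big(2+\log_\alpha\frac{4e^{c+1}}\delta\Big).
\]
This is at most $\eps d$ if $\delta$ is small.
\end{proof}

\section{Towers: technical lemmas}\label{sec:towers}

We begin by comparing the search with $\cT$.

\begin{lemma}\label{lem:height}
Uniformly in $k\ge0$, we have $\Pr(k(u)\ge k)\le e^{-\kappa k+o(d)}$.
\end{lemma}

\begin{proof}
Assume $k\ge2$. If $k(u)\ge k$, then generations $0,\dots,k-1$ of the search tree form a plane tree $F$ of height $k-1$ with fewer than $s$ vertices. Fix such an $F$. Let $j_1,j_2,\dots$ be the numbers of children of its vertices at depth at most $k-2$, in breadth-first order.

Let $m_i$ be the number of undiscovered neighbours of the $i$th vertex when its exploration begins. The conditional probability that exactly $j_i$ of the corresponding edges are open is
\[
\binom{m_i}{j_i}p^{j_i}(1-p)^{m_i-j_i}\le e^{-c}\frac{c^{j_i}}{j_i!}\cdot e^{p(d-m_i+j_i)}.
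\]
In every run of the search that produces $F$, \eqref{eq:iso} gives $\sum_i(d-m_i+j_i)\le s\log_2s+s$. Weight each such run by $\prod_ie^{-p(d-m_i+j_i)}$ and condition step by step. The total weighted probability is at most $\prod_ie^{-c}c^{j_i}/j_i!$, which is the probability that $\cT$ agrees with $F$ up to generation $k-1$. Summing over $F$,
\[
\Pr(k(u)\ge k)\le e^{p(s\log_2s+s)}\,\Pr(0<Z_{k-1}<s).
\]
Now apply Lemma~\ref{lem:RW}.
\end{proof}

For the lower bound on the diameter we need towers in prescribed parts of the cube. Let $V_0=\{w:w_1=w_2=0\}$, and let $V_i=V_0+e_i$ for $i=1,2$. An \emph{$(i,k)$-tower at $b\in V_0$} is a tree $U\subset V_i$ rooted at $b+e_i$, of height at least $k$ and with fewer than $s$ vertices, such that the open edges meeting $U$ are exactly its own edges and $\{b,b+e_i\}$. Let $\pi_k$ be the probability that a given $b$ has an $(i,k)$-tower.

\begin{lemma}\label{lem:tower}
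If $k=O(d)$ then $\pi_k=e^{-\kappa k+o(d)}$.
\end{lemma}

\begin{proof}
Closing the edge $\{b,b+e_i\}$ turns a tower into a component with $k(b+e_i)\ge k$. The upper bound thus follows from Lemma~\ref{lem:height}.

For the lower bound, fix a large integer $M$. Consider plane trees with a \emph{spine}, meaning a path $w_0,\dots,w_k$ from the root with three properties: $w_k$ is a leaf; each spine vertex has at most $M$ children; and each subtree hanging off the spine has at most $M$ vertices. Such a tree has at most $kM^2+1$ vertices, and hence at most that many spines. Let $q_M=\Pr(|\cT|\le M)$. The expected number of spines of $\cT$ is $e^{-c}a_M^k$, where
\[
a_M=\sum_{j=1}^Me^{-c}\frac{c^j}{j!}\,j\,q_M^{j-1}\longrightarrow ce^{-c(1-q)}=c_*\qquad(M\to\infty).
\]
So $\cT$ has a spine with probability at least $a_M^ke^{-o(d)}$.

Fix a tree $F$ with a spine and with $n=O(d)$ vertices. We embed it in $V_i$ in breadth-first order, sending the root to $b+e_i$. Call a vertex of $V_i$ \emph{crowded} if it has at least $d^{2/3}$ neighbours among the vertices used so far. Two vertices of the cube have at most two common neighbours, so there are $O(n^2/d^{4/3})=O(d^{2/3})$ crowded vertices.

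Place each new vertex at an unused neighbour of its parent's image $w$, avoiding the neighbours of all crowded vertices other than $w$. Once a vertex is crowded, it gains no neighbours except its own children. Hence no vertex ever has more than $d^{2/3}+M+1$ used neighbours, and there are $d-O(d^{2/3})$ choices at every step. This gives at least $d^{n-1}e^{-o(d)}$ embeddings.

Each embedded tree is a tower with probability at least $p^n(1-p)^{dn}$. It arises from at most $\prod_wj_w!$ pairs consisting of a plane tree and an embedding, where $j_w$ is the number of children of $w$. Distinct embedded trees give disjoint events, so
\[
\pi_k\ge e^{-o(d)}\sum_F\prod_{w\in F}e^{-c}\frac{c^{j_w}}{j_w!}\ge a_M^ke^{-o(d)}.
\]
Since $M$ was arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:exist}
Fix $\eta>0$ and $i\in\{1,2\}$. Uniformly over $k$ and deterministic sets $W\subset V_0$ with $|W|\ge e^{\kappa k+\eta d}$, whp some vertex of $W$ has an $(i,k)$-tower.
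\end{lemma}

\begin{proof}
Let $Y$ count these vertices. Then $\E Y=|W|\pi_k\to\infty$. A tower is an open component of $V_i$ with a single exit, so towers $U,U'$ at distinct vertices $b,b'$ are disjoint.

For fixed disjoint trees $U,U'$, the events that they are towers are independent unless some edge of $Q$ joins $U$ to $U'$. By~\eqref{eq:iso} there are at most $s\log_2(2s)$ such edges, and both events require them to be closed. The joint probability thus exceeds the product by a factor of at most $(1-p)^{-s\log_2(2s)}=e^{o(d)}$. Given $b$, $U$ and the translate $U'+b'$, at most $s^2d$ choices of $b'$ make the trees adjacent. Therefore
\[
\operatorname{Var}Y\le\E Y+|W|s^2d\,e^{o(d)}\pi_k^2=o\big((\E Y)^2\big),
\]
and Chebyshev's inequality finishes the proof.
\end{proof}

\section{Paths: technical lemmas}\label{sec:paths}

In this section we treat the two models together. In the \emph{Bernoulli model}, let $X_e=1/d$ if $e$ is open and $X_e=\infty$ otherwise, so that $T=\dist/d$, and put $\mu=\tau_c$. In the \emph{exponential model}, put $\mu=\theta$.

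\begin{proposition}\label{prop:weak}
In either model, fix $\beta\in(0,1]$ and $y>\mu(\beta)$. Then
\[
\min_{|z|\le\beta d}\Pr(T(0,z)\le y)\ge e^{-o(d)}.
\]
\end{proposition}

\subsection{A family of paths without shortcuts}

Fix $\beta\in(0,1]$ and $t>0$. Take a Poisson process of rate $t$ on $[0,1]$. With probability $\beta$ condition it to have an odd number of points, and otherwise condition it to have an even number. Let $\varphi(r)$ be the probability that a given interval of length $r$ then contains an odd number of points. This is a smooth function of $r$, and it does not depend on the position of the interval.

\begin{lemma}\label{lem:entropy}
For all $r\in(0,1]$ we have $\psi_{\varphi(r)}(rt)\le r\,\psi_\beta(t)$.
\end{lemma}

\begin{proof}
By continuity we may take $r=k/n$. Split $[0,1]$ into $n$ equal cells, and let $Y_1,\dots,Y_n\in\mathbb Z/2\mathbb Z$ be the parities of their numbers of points. Write $g_a(0)=e^{-a}\cosh a$ and $g_a(1)=e^{-a}\sinh a$.

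Before conditioning, the $Y_i$ are independent and identically distributed. Given that their sum is $j$, they are exchangeable. Write $\E_j$ for this conditional expectation, and $K_j(i)$ for the relative entropy of the conditional law of $(Y_1,\dots,Y_i)$ with respect to the unconditional one. By the chain rule, exchangeability and convexity of relative entropy, the increments of $K_j$ are non-decreasing. Hence $K_j(n-k)\le(1-r)K_j(n)$, which is Han's inequality. On the other hand, Bayes' formula and exchangeability give
\[
K_j(n-k)=\E_j\log g_{rt}(Y_1+\dots+Y_k)-\log g_t(j),\qquad K_j(n)=-\log g_t(j).
\]
Thus $\E_j\log g_{rt}(Y_1+\dots+Y_k)\le r\log g_t(j)$. Averaging over $j$ yields $\psi_{\varphi(r)}(rt)-rt\le r(\psi_\beta(t)-t)$.
\end{proof}

Now set
\begin{equation}\label{eq:c0}
x=t\psi_\beta'(t),\qquad c_0=e^{I(x,\beta)/x}=\frac{et}x\,e^{-\psi_\beta(t)/x},\qquad\rho=\frac{c_0}d.
\end{equation}

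\begin{lemma}\label{lem:family}
Fix $\delta\in(0,x)$ and $\omega>0$, and let $|z|/d\to\beta$. For large $d$ there are an integer $\ell$ with $|\ell-xd|\le\omega d$ and a family $\cP$ of self-avoiding paths of length $\ell$ from $0$ to $z$, with the following properties.
\begin{enumerate}
\item[(i)] $|\cP|\rho^\ell\ge e^{-\omega d}$.
\item[(ii)] For all $k\ge\delta d$ and $a,b\in Q$, at most $\rho^{-k}e^{\omega d}$ paths of length $k$ from $a$ to $b$ occur as subpaths of members of $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1/\eta$ be a large fixed integer. Constants in $O(\eta)$ may depend on $\beta$, $t$ and $\delta$. Give each coordinate $i$ an independent Poisson process of rate $t$ on $[0,1]$, conditioned on its number of points having parity $z_i$. Flipping the coordinates at these times produces a walk from $0$ to $z$. Each such walk of length $\ell$ is produced with probability $t^\ell\exp(-d\psi_{|z|/d}(t))/\ell!$.

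Condition further on any two points of the same process being more than $\eta$ apart. For each process this discards an event of probability $O(\eta)$, and changes the mean number of points in any interval by $O(\eta)$. The probability of any given walk therefore grows by a factor of at most $e^{O(\eta)d}$.

Divide $[0,1]$ into cells of length $\eta/2$. The processes are still independent, so by the law of large numbers the following hold whp.
\begin{enumerate}
\item[(a)] Every cell contains the point of some process that has only one point.
\item[(b)] For every $r$, every interval of length $r$ contains $(rx+O(\eta))d$ points in total, and $(\varphi(r)+O(\eta))d$ of the processes have an odd number of points in it.
\end{enumerate}
For (b) it suffices to consider unions of cells, since each cell holds $O(\eta)d$ points.

These properties make the walk self-avoiding. Indeed, consecutive flips spanning time at most $\eta$ use distinct coordinates, while consecutive flips spanning a longer time include a coordinate that is flipped only once.

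By the pigeonhole principle there is $\ell=(x+O(\eta))d$ such that, with probability $\Omega(1/d)$, (a) and (b) hold and the walk has length $\ell$. Let $\cP$ be the set of walks arising in this way. Then~\eqref{eq:c0} and Stirling's formula give
\[
|\cP|\rho^\ell\ge e^{-O(\eta)d}\,\ell!\,(\rho/t)^\ell e^{d\psi_\beta(t)}\ge e^{-O(\eta)d}.
\]

Suppose a member of $\cP$ has a subpath of length $k\ge\delta d$ from $a$ to $b$, and put $r=\min(1,k/(xd))$. By (b), $|a+b|/d=\varphi(r)+O(\eta)$. Using~\eqref{eq:gf} at $rt$,
\[
N_k(a+b)\rho^k\le k!\Big(\frac\rho{rt}\Big)^ke^{d\psi_{|a+b|/d}(rt)}
\le\exp\Big(d\big(\psi_{\varphi(r)}(rt)-r\psi_\beta(t)+O(\eta)\big)\Big).
\]
By Lemma~\ref{lem:entropy} this is at most $e^{O(\eta)d}$. It remains to take $\eta$ small.
\end{proof}

\subsection{The second moment}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
By passing to subsequences, we may assume that $|z|/d$ converges. Suppose first that the limit is positive. Since $\mu$ is non-decreasing, we may take the limit to be $\beta$.

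We shall choose $t$, define $x$, $c_0$ and $\rho$ by~\eqref{eq:c0}, and find constants $M$ and $C$ with the following property. For each small fixed $\omega>0$ and all large $d$, every self-avoiding path $\xi$ of length $|\xi|\le(x+\omega)d$ has an event $E_\xi$, determined by its edges, such that:
\begin{enumerate}
\item[(E1)] $E_\xi$ implies that $\xi$ has weight at most $y$, and implies $E_{\xi'}$ for every subpath $\xi'$;
\item[(E2)] $\Pr(E_\xi)\le(M/d)^{|\xi|}$;
\item[(E3)] $e^{-C\omega d}\le\Pr(E_\xi)\rho^{-|\xi|}\le e^{C\omega d}$.
\end{enumerate}

In the Bernoulli model, choose $t$ so that $\tau_c(\beta)<x<y$. Then $c_0<c$ by Lemma~\ref{lem:rate}. Retain each open edge independently with probability $c_0/c$, and let $E_\xi$ be the event that all edges of $\xi$ are open and retained.

In the exponential model, take $t=\theta(\beta)$, so that $xc_0/e=t<y$. Choose a probability density $f(a)=e^{-\lambda a}/B$ on a bounded interval $[0,M]$, with mean $m$, such that
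\[
Be^{\lambda m}=c_0\qquad\text{and}\qquad xm<y.
\]
This is possible because an untruncated exponential density has $Be^{\lambda m}=em$; we truncate one far enough out and then rescale it. Let $E_\xi$ be the event that $dX_e\le M$ for every edge of $\xi$, and that
\[
\Big|\sum_{e\in\xi'}dX_e-m|\xi'|\Big|\le\omega d\qquad\text{for every subpath $\xi'$ of $\xi$.}
\]
Properties (E1) and (E2) are immediate. If the variables $dX_e$ had density $f$, then $E_\xi$ would hold whp, by Hoeffding's inequality. On $E_\xi$, the ratio of their true joint density to $f^{\otimes|\xi|}$ equals $\rho^{|\xi|}$ up to a factor of at most $e^{\lambda\omega d+O(1)}$. This proves (E3).

Now set $\delta=\min(x/2,1/(4eM^2))$, and take $\ell$ and $\cP$ from Lemma~\ref{lem:family}. Note that $\delta$ does not depend on $\omega$. Let $Y$ be the number of $\gamma\in\cP$ for which $E_\gamma$ occurs. Then $\E Y\ge e^{-(C+1)\omega d}$.

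Fix $\gamma\in\cP$. Given $\gamma'\in\cP$, cut it at every vertex of $\gamma$ and discard the pieces that are edges of $\gamma$. Call the remaining pieces its \emph{excursions}. The set of excursions determines $\gamma'$. To see this, note that if two paths from $0$ to $z$ agree outside $\gamma$, then their symmetric difference is a subgraph of $\gamma$ with all degrees even, and so has no edges. The excursions are edge-disjoint from each other and from $\gamma$, so
\[
\Pr(E_{\gamma'}\mid E_\gamma)\le\prod_{\xi\text{ an excursion of }\gamma'}\Pr(E_\xi).
\]

Call an excursion \emph{short} if its length is less than $\delta d$, and \emph{long} otherwise. We count those of length one by~\eqref{eq:iso} and the other short ones by~\eqref{eq:short}. By (E2), the sum of $\Pr(E_\xi)$ over all possible short excursions is at most
\[
\frac Md(\ell+1)\log_2(\ell+1)+(\ell+1)^2\sum_{2\le k<\delta d}\Big(\frac kd\Big)^{1/2}\Big(\frac{eM^2k}d\Big)^{k/2}=O(\sqrt d).
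\]
Summing the products over all \emph{sets} of short excursions therefore gives at most $e^{O(\sqrt d)}$. By (E3) and Lemma~\ref{lem:family}(ii), the sum of $\Pr(E_\xi)$ over all possible long excursions is at most $(\ell+1)^3e^{(C+1)\omega d}$. A path in $\cP$ has at most $2x/\delta$ long excursions. Hence
\[
\sum_{\gamma'\in\cP}\Pr(E_{\gamma'}\mid E_\gamma)\le e^{O(\sqrt d)}\big(1+(\ell+1)^3e^{(C+1)\omega d}\big)^{2x/\delta}.
\]
It follows that $\Pr(Y>0)\ge(\E Y)^2/\E Y^2\ge e^{-C'\omega d}$, with $C'$ independent of $\omega$. Since $\omega$ was arbitrary, this settles the case of a positive limit.

Finally, suppose that $|z|/d\to0$. Fix a small $a\in(0,\beta)$ with $y-4a>\mu(\beta)$, and choose $z'$ of weight $\lfloor ad\rfloor$. By the case just proved, $\Pr(T(0,z')\le y-4a)\ge e^{-o(d)}$. In either model, $X_e\le2/d$ with probability at least $1/d$. Starting from $z'$, repeatedly look for such an edge that leads closer to $z$. With $n=|z+z'|\le2ad$, this reaches $z$ with probability at least
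\[
\prod_{j=1}^n\frac j{2d}\ge\Big(\frac n{2ed}\Big)^n\ge\Big(\frac ae\Big)^{2ad},
\]
and the resulting path has weight at most $4a$. Harris's inequality gives $\Pr(T(0,z)\le y)\ge(a/e)^{2ad}e^{-o(d)}$, and $a$ can be arbitrarily small.
\end{proof}

\section{Upper Bound on the Diameter}\label{sec:upper}

We now prove the two estimates from Section~\ref{sec:upperproof}.

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
Part (i) follows from Lemma~\ref{lem:height} and a union bound over $u$.

For (ii), call the list of examined edges and their states the \emph{record} of a search. The possible records from $u$ are the translates of the possible records from $0$. Suppose that records from $u$ and from $v$ have disjoint discovered sets. An edge appearing in both must join the two sets, and is closed in both. By~\eqref{eq:iso}, the probability that both records occur is at most $(1-p)^{-s\log_2(2s)}=e^{o(d)}$ times the product of their probabilities.

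Given two records from $0$, at most $s^22^de^{dH(\beta)}$ pairs $(u,v)$ translate them into records with $\Delta(u,v)\ge\beta d$. By Lemma~\ref{lem:height}, the expected number of pairs with disjoint discovered sets, $\Delta(u,v)\ge\beta d$, $k(u)=k$ and $k(v)=k'$ is therefore at most
\[
\exp\big((\log2+H(\beta))d-\kappa(k+k')+o(d)\big).
\]
Sum this over the at most $s^2$ pairs $(k,k')$ that violate (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
Choose $\eps'>0$ small, and then $\delta>0$ small enough for Lemma~\ref{lem:steer} to hold with $\eps'$ and $A=\alpha/(\alpha-1)$. By Lemma~\ref{lem:rate} we can arrange that
\[
\tau_{c'}(\beta')<\tau_c(\beta)+\frac\eps2,\qquad\text{where}\quad c'=(1-\delta)c,\quad\beta'=\min\Big(1,\frac{\beta+2\eps'}{1-\delta}\Big),
\]
and that $\eps'\le\eps/4$. Fix a set $J$ of $m=\lfloor\delta d\rfloor$ coordinates, and fix $u$ and $v$.

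Suppose that $u$ is large. Given the search from $u$, the edges with no endpoint in $R(u)\setminus S(u)$ are still independent and open with probability $p$. By Lemmas~\ref{lem:queue} and~\ref{lem:steer}, except on an event of probability $2^me^{-\Omega(s)}$, the steering procedure from $(R(u),S(u))$ succeeds for every target $\sigma\in\{0,1\}^J$. The same holds for $v$.

Having run both searches, we choose a set $\Sigma$ of $\lceil e^{m/10}\rceil$ patterns with the following property: if $\sigma,\sigma'\in\Sigma$ are distinct and $a\in R(u)\cup R(v)$, then $\sigma'$ does not lie between $a_J$ and $\sigma$. Such a set exists. For independent uniform patterns, each requirement fails with probability $(3/4)^m$, and $2s\lceil e^{m/10}\rceil^2(3/4)^m\to0$.

Run the steering procedures from $u$ and from $v$, but only for targets $\sigma\in\Sigma$. If they all succeed, they produce vertices $a_\sigma,b_\sigma\in Q_\sigma$ with
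\[
\dist(u,a_\sigma)\le k(u)+\eps'd,\qquad\dist(v,b_\sigma)\le k(v)+\eps'd,\qquad|a_\sigma+b_\sigma|\le(\beta+2\eps')d.
\]
By Lemma~\ref{lem:steer}(b) and the choice of $\Sigma$, every edge examined so far, including during the two searches, has an endpoint whose pattern is outside $\Sigma$. Conditionally on all we have seen, the subcubes $Q_\sigma$ with $\sigma\in\Sigma$ therefore carry independent percolations with parameter $p$.

Each of these subcubes has dimension $d'=d-m$. Moreover $p\ge c'/d'$ and $|a_\sigma+b_\sigma|\le\beta'd'$. By Proposition~\ref{prop:weak}, with probability at least $e^{-o(d)}$ there is an open path in $Q_\sigma$ from $a_\sigma$ to $b_\sigma$ of length at most $(\tau_c(\beta)+\eps/2)d$. One such path gives the desired bound on $\dist(u,v)$. The probability that the pair $(u,v)$ violates the proposition is thus at most
\[
2^{m+1}e^{-\Omega(s)}+\exp\big(-e^{m/10-o(d)}\big)=o(4^{-d}).
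\]
A union bound over pairs completes the proof.
\end{proof}

\section{Lower Bound on the Diameter}\label{sec:lower}

We look for two towers whose bases lie in $L_1$ at Hamming distance about $\beta d$. We choose the heights so that such pairs only just exist. They are then too few for any of them to have unusually close bases.

\begin{lemma}\label{lem:bases}
Fix $\beta\in[1/2,1)$, and let $W_0$ be the largest component of the graph of open edges inside $V_0$. Whp there are a set $W_1\subset W_0$ with $|W_1|\ge2^de^{-o(d)}$ and, for each $b\in W_1$, a set $W(b)\subset W_0$ with $|W(b)|\ge e^{dH(\beta)-o(d)}$, such that
\[
\big||b+b'|-\beta d\big|\le3d^{2/3}\qquad\text{for all }b'\in W(b).
\]
\end{lemma}

\begin{proof}
By~\cite{AKS}, whp $|W_0|=\Omega(2^d)$. Assume this, and call a vertex of $V_0$ \emph{near} if it is within Hamming distance $d^{2/3}$ of $W_0$. The bounded differences inequality, applied to the distance to $W_0$, shows that all but a $o(1)$ fraction of $V_0$ is near. Consequently, for at least half of the vertices $a\in V_0$, both $a$ and at least half of the sphere of radius $\lfloor\beta d\rfloor$ about $a$ in $V_0$ are near. Send each near vertex to a closest vertex of $W_0$. This map is at most $e^{o(d)}$-to-one, so the images of these centres and spheres provide the required sets.
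\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:diam}]
Fix $\beta\in[1/2,1)$ and $0<x<\tau_c(\beta)$, and take $\zeta$ from Lemma~\ref{lem:first}. Fix $0<\eta<\min(\zeta/3,H(\beta))$, and set
\[
k_1=\lfloor(\log2-\eta)d/\kappa\rfloor,\qquad k_2=\lfloor(H(\beta)-\eta)d/\kappa\rfloor.
\]
Call $(b,b')\in V_0^2$ \emph{remote} if $\big||b+b'|-\beta d\big|\le3d^{2/3}$, there is a $(1,k_1)$-tower at $b$, and there is a $(2,k_2)$-tower at $b'$.

The edges inside $V_0$, the edges meeting $V_1$, and the edges meeting $V_2$ form three disjoint sets. We reveal them in this order. The first set determines $W_1$ and the sets $W(b)$ of Lemma~\ref{lem:bases}. By Lemma~\ref{lem:exist}, whp the second gives a $(1,k_1)$-tower at some $b\in W_1$, and whp the third gives a $(2,k_2)$-tower at some $b'\in W(b)$. All vertices of $W_0$ are large, so whp $W_0\subset L_1$. Hence whp $L_1$ contains a remote pair.

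A shortest open path between the two vertices of a remote pair does not enter either tower, so it uses none of the edges that determine them. By Lemmas~\ref{lem:first} and~\ref{lem:tower}, the expected number of remote pairs with $\dist(b,b')\le xd$ is at most
\[
2^de^{dH(\beta)+o(d)}\,\pi_{k_1}\pi_{k_2}\,e^{-\zeta d}=e^{(2\eta-\zeta)d+o(d)}=o(1).
\]
Every open path between the two towers passes through both bases. So whp $\diam(L_1)\ge k_1+xd+k_2$. Now let $\eta\downarrow0$ and $x\uparrow\tau_c(\beta)$, and take the supremum over $\beta\in[1/2,1)$. By continuity, this supremum is $D(c)$.
\end{proof}

\section{The Covering Time}\label{sec:cover}

From now on the weights are exponential. Let $R(u)$ be the set of the $s$ vertices closest to $u$ for $T$, and let $h(u)=\max_{a\in R(u)}T(u,a)$. The time $h(u)$ takes the place of the tower height.

\subsection{Bounding the passage times from above}

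We may reveal $R(u)$ by running Richardson's model from $u$. When $j<s$ vertices have been reached, \eqref{eq:iso} shows that there are at least $jd_*$ boundary edges, where $d_*=d-\log_2s$. The next vertex is reached through a uniformly chosen boundary edge, after an exponential time whose rate is the number of such edges.

\begin{lemma}\label{lem:yule}
With $\lambda_d=(1-1/d)d_*=(1-o(1))d$, we have $\E e^{\lambda_dh(u)}\le sd$. Moreover, for each fixed $\eps>0$, whp $|u+a|\le\eps d$ for all $u$ and all $a\in R(u)$.
\end{lemma}

\begin{proof}
The expectation is at most
\[
\prod_{j=1}^{s-1}\Big(1-\frac{1-1/d}j\Big)^{-1}\le d\prod_{j=2}^{s-1}\frac j{j-1}\le sd.
\]
Next, the conditional probability that vertex number $j+1$ is reached from a specified earlier vertex is at most $d/(jd_*)\le2/j$. The expected number of vertices at depth $k$ in the resulting tree is therefore at most $(2+2\log s)^k/k!$. For $k=\lceil\eps d\rceil$ this is $o(2^{-d})$.
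\end{proof}

For fixed $u$, define \emph{residual weights} $X'_e$ as follows. If $e$ joins $a\in R(u)$ to a vertex outside $R(u)$, let $X_e'=X_e-(h(u)-T(u,a))$. If $e$ does not meet $R(u)$, let $X_e'=X_e$. Give the edges inside $R(u)$ new independent exponential weights. By the lack of memory property, the $X'_e$ are independent exponentials of mean $1$, independent of the growth from $u$ up to time $h(u)$. Writing $T'$ for the corresponding passage times, we have
\begin{equation}\label{eq:residual}
T(u,w)\le h(u)+T'(a,w)\qquad\text{for all }a\in R(u)\text{ and }w\in Q,
\end{equation}
as one sees by following a path from its last visit to $R(u)$.

For $u,v\in Q$, put $\beta_{uv}=\max(1/2,|u+v|/d)$.

\begin{proposition}\label{prop:linkexp}
For each fixed $\eps>0$, whp all $u,v$ satisfy
\[
T(u,v)\le h(u)+h(v)+\theta(\beta_{uv})+\eps.
\]
\end{proposition}

\begin{proof}
Since $\theta$ is uniformly continuous on $[1/2,1]$, it suffices to fix $\beta\in[1/2,1]$ and prove the bound with $\theta(\beta)$ for all pairs with $|u+v|\le\beta d$. We follow the proof of Proposition~\ref{prop:link}, with small constants $\eps'$ and $\delta$. By Lemma~\ref{lem:yule} we need only treat outcomes in which $|a+b|\le(\beta+2\eps')d$ for all $a\in R(u)$ and $b\in R(v)$.

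Call an edge open for $u$ if $X'_e\le-\log(1-2/d)$. This is percolation with $c=2$, and open edges have $X'_e\le3/d$. Apply Lemma~\ref{lem:steer} with $S=R=R(u)$. By~\eqref{eq:residual}, with probability $1-2^me^{-\Omega(s)}$ it finds, for every $\sigma$, a vertex $a_\sigma\in Q_\sigma$ within Hamming distance $\eps'd$ of $R(u)$ and with $T(u,a_\sigma)\le h(u)+3\eps'$. We obtain $b_\sigma$ from $v$ in the same way.

The sets $R(u)$ and $R(v)$, and the passage times to their elements, can be found by examining only edges that meet these sets. Choose $\Sigma$ as before, and steer only towards its members. Then no weight inside any $Q_\sigma$ with $\sigma\in\Sigma$ has been examined, and $|a_\sigma+b_\sigma|\le(\beta+4\eps')d$. If $\eps'$ and $\delta$ are small, Proposition~\ref{prop:weak} shows that each of these subcubes independently joins $a_\sigma$ to $b_\sigma$ in time $\theta(\beta)+\eps/2$, with probability at least $e^{-o(d)}$. Taking also $6\eps'\le\eps/2$, we find again that each pair fails with probability $o(4^{-d})$.
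\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:cover}]
Fix $\eps>0$. The Hamming sphere about $u$ that contains $v$ has at most $e^{dH(\beta_{uv})}$ vertices. By Lemma~\ref{lem:yule}, Markov's inequality and a union bound, whp $h(0)\le\eps$ and $h(v)\le H(\beta_{0v})+\eps$ for all $v$. Proposition~\ref{prop:linkexp} then gives $\max_vT(0,v)\le\Gamma+3\eps$.

For the second bound, define $R_u(v)$ and $h_u(v)$ in the same way as $R(v)$ and $h(v)$, but using the residual weights for $u$. Then $h_u(v)$ is independent of $h(u)$ and has the same law, so $\E e^{\lambda_d(h(u)+h_u(v))}\le(sd)^2$. By a union bound, whp
\[
h(u)+h_u(v)\le\log2+H(\beta_{uv})+\eps\qquad\text{for all }u,v.
\]
If $R_u(v)$ meets $R(u)$, then $T(u,v)\le h(u)+h_u(v)$ by~\eqref{eq:residual}. Otherwise the two systems of weights agree inside $R_u(v)$, so $h(v)\le h_u(v)$, and we apply Proposition~\ref{prop:linkexp}. In both cases $T(u,v)\le\Gamma+\log2+2\eps$.
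\end{proof}

\subsection{Bounding the passage times from below}

In this model a single vertex whose edges are all slow serves as a tower. Let $w(v)$ be the least weight of an edge at $v$. It is exponential with rate $d$, and these variables are independent over the vertices of even Hamming weight.

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:cover}]
Fix $\beta\in[1/2,1)$ and $0<t<\theta(\beta)$, and let $j=2\lfloor\beta d/2\rfloor$. A self-avoiding path of length $k$ has weight at most $t$ with probability at most $t^k/k!$. By~\eqref{eq:gf}, there is therefore $\zeta>0$ such that $\Pr(T(u,v)\le t)\le e^{-\zeta d}$ whenever $|u+v|=j$ and $d$ is large. Fix $0<\eta<\min(\zeta/3,H(\beta))$, and put
\[
a_1=\log2-\eta,\qquad a_2=H(\beta)-\eta.
\]

By independence, whp some $v$ with $|v|=j$ has $w(v)\ge a_2$. For a fixed $v$, given that $w(v)\ge a_2$, subtracting $a_2$ from the weights at $v$ restores the original law and lowers $T(0,v)$ by exactly $a_2$. So the expected number of $v$ with $|v|=j$, $w(v)\ge a_2$ and $T(0,v)\le a_2+t$ is at most $e^{(\eta-\zeta)d}=o(1)$. Hence whp $\max_vT(0,v)\ge a_2+t$.

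Similarly, whp some vertex $u$ of even weight with $u_1=0$ has $w(u)\ge a_1$. Choose one such $u$ by looking only at the values of $w$ on those vertices. There are $e^{dH(\beta)-o(d)}$ vertices $v$ with $v_1=1$ and $|u+v|=j$, so whp one of them has $w(v)\ge a_2$. Subtracting at both ends, we see that the expected number of pairs with
\[
|u+v|=j,\qquad w(u)\ge a_1,\qquad w(v)\ge a_2,\qquad T(u,v)\le a_1+a_2+t
\]
is at most $e^{(2\eta-\zeta)d}=o(1)$. Hence whp $\max_{u,v}T(u,v)\ge a_1+a_2+t$.

In both bounds, let $\eta\downarrow0$ and $t\uparrow\theta(\beta)$, and take the supremum over $\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABP} L.~Addario-Berry, B.~Balle and G.~Perarnau, Diameter and stationary distribution of random $r$-out digraphs, \emph{Electron. J. Combin.} 27 (2020).

\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi, Largest random component of a $k$-cube, \emph{Combinatorica} 2 (1982).

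\bibitem{ADLZ} M.~Anastos, S.~Diskin, L.~Lichev and M.~Zhukovskii, Diameter and mixing time of the giant component in the percolated hypercube, preprint (2025).

\bibitem{BJR} B.~Bollob\'as, S.~Janson and O.~Riordan, The phase transition in inhomogeneous random graphs, \emph{Random Structures Algorithms} 31 (2007).

\bibitem{BK} B.~Bollob\'as and Y.~Kohayakawa, On Richardson's model on the hypercube, in \emph{Combinatorics, Geometry and Probability}, Cambridge University Press, 1997.

\bibitem{BKL} B.~Bollob\'as, Y.~Kohayakawa and T.~\L uczak, On the diameter and radius of random subgraphs of the cube, \emph{Random Structures Algorithms} 5 (1994).

\bibitem{DEKK} S.~Diskin, J.~Erde, M.~Kang and M.~Krivelevich, Isoperimetric inequalities and supercritical percolation on high-dimensional graphs, \emph{Combinatorica} 44 (2024).

\bibitem{EKK} J.~Erde, M.~Kang and M.~Krivelevich, Expansion in supercritical random subgraphs of the hypercube and its consequences, \emph{Ann. Probab.} 51 (2023).

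\bibitem{FR} D.~Fernholz and V.~Ramachandran, The diameter of sparse random graphs, \emph{Random Structures Algorithms} 31 (2007).

\bibitem{FP} J.~A.~Fill and R.~Pemantle, Percolation, first-passage percolation and covering times for Richardson's model on the $n$-cube, \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Han} T.~S.~Han, Nonnegative entropy measures of multivariate symmetric correlations, \emph{Information and Control} 36 (1978).

\bibitem{Hart} S.~Hart, A note on the edges of the $n$-cube, \emph{Discrete Math.} 14 (1976).

\bibitem{J} S.~Janson, One, two and three times $\log n/n$ for paths in a complete graph with random weights, \emph{Combin. Probab. Comput.} 8 (1999).

\bibitem{KS} N.~Kistler and A.~Schertzer, Undirected polymers in random environment: path properties in the mean field limit, preprint (2020).

\bibitem{M1} A.~Martinsson, Unoriented first-passage percolation on the $n$-cube, \emph{Ann. Appl. Probab.} 26 (2016).

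\bibitem{M2} A.~Martinsson, First-passage percolation on Cartesian power graphs, \emph{Ann. Probab.} 46 (2018).

\bibitem{RW} O.~Riordan and N.~Wormald, The diameter of sparse random graphs, \emph{Combin. Probab. Comput.} 19 (2010).

\end{thebibliography}

\end{document}
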